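\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fC}{\mathfrak C}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title[Non-vanishing of twisted $\GL(n)$ $L$-functions]{Non-vanishing of twisted $\GL(n)$ $L$-functions beyond the range of the large sieve}
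\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(n)$ over $\Q$, with $n\ge13$. We prove that $L(s,\pi\otimes\chi)\ne0$ for infinitely many primitive Dirichlet characters $\chi$ whenever $\Re s>1-\theta_n$, where $\theta_n$ is explicit and
$$\theta_n>\frac2n,\qquad \frac2{\theta_n}=n-\frac14+O\Big(\frac1n\Big).$$
This improves the range $\Re s>1-2/n$ of Luo. We also save a power over the large sieve in a second moment of twisted central values.
\end{abstract}
\maketitle

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_\Q)$ of conductor $\ff$, with Dirichlet coefficients $\lambda(m)$. For a primitive character $\chi$ of conductor prime to $\ff$, the twisted $L$-function is
$$L(s,\pi\otimes\chi)=\sum_{m\ge1}\lambda(m)\chi(m)m^{-s}\qquad(\Re s>1).$$
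Given $s$ with $\Re s\ge1/2$, one expects infinitely many of these twists to be non-zero at $s$. Luo \cite{Lu} proved this for $\Re s>1-2/n$, which is the range that the large sieve inequality gives. As far as we know, the number $1-2/n$ has not since been lowered for any $n\ge5$. We lower it for every $n\ge13$. Put
\begin{equation}\label{theta}
\theta_n=\frac{4n-1-\frac3{n+1}}{2n^2-n+5}=\frac2n+\frac{n-13+\frac3{n+1}}{n(2n^2-n+5)}.
\end{equation}

\begin{thm}\label{main}
Let $n\ge13$ and $\Re s>1-\theta_n$. There are infinitely many even primitive Dirichlet characters $\chi$, of conductor prime to any given positive integer, such that $L(s,\pi\otimes\chi)\neq0$.
\end{thm}

The theorem is unconditional, and $\pi$ may have any level and archimedean type. It does not reach the central point, and we obtain no improvement for $5\le n\le12$.

For $n=2$, non-vanishing at the central point goes back to Shimura \cite{Sh} for holomorphic forms, and Rohrlich \cite{Ro} treated all cusp forms and all points. For general $n$, Barthel and Ramakrishnan \cite{BR} obtained the range $\Re s>1-1/n$, and $\Re s>1-2/(n+1)$ for tempered $\pi$. Luo, Rudnick and Sarnak \cite{LRS} derived their bounds towards Selberg's conjecture from the Rankin--Selberg analogue of the latter range. Luo \cite{Lu} then replaced $n+1$ by $n$, which settles the case $n=3$. More recently Radziwi\l\l\ and Yang \cite{RY} reached the endpoint $s=1/2$ of Luo's range for $n=4$. On this scale, Theorem \ref{main} replaces $n$ by $n-1/4+O(1/n)$.

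We prove Theorem \ref{main} by computing a first moment. Fix an integer $\omega\ge1$. For large $T$, let $M$ be a product of $\omega$ distinct primes in $[T,2T]$, and put
\begin{equation}\label{param}
Q=M^{2n-\frac52-\frac1{n+1}},\qquad C=QM^2 .
\end{equation}
Let $\cF$ be the set of characters $\chi=\chi_q\prod_{p\mid M}\chi_p$, where $q$ is a prime in $[Q,2Q]$, and $\chi_q$, $\chi_p$ are even primitive characters modulo $q$ and $p^2$. These have conductor $qM^2\asymp C$, and $|\cF|\asymp Q^2M^2/\log Q$.

\begin{thm}\label{moment}
Let $n\ge13$ and $\Re s>1-\theta_n$, and let $\omega$ be large enough in terms of $n$ and $s$. There is $\delta>0$ such that for every fixed integer $\ell\geq1$,
$$\frac1{|\cF|}\sum_{\chi\in\cF}\bar\chi(\ell)L(s,\pi\otimes\chi)=\frac{\lambda(\ell)}{\ell^s}+O(M^{-\delta}).$$
\end{thm}

The new input is a mean square estimate for the sums
$$S(\alpha,r)=\sum_{m\equiv r\,(M)}\lambda(m)e(m\alpha)V(m/N),$$
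where $V$ is smooth and supported in $[1,2]$.

\begin{thm}\label{sieve}
Let $n\ge13$, $\frac12\le N\le M^{n^2-2}$ and $(c,M)=1$. Then
\begin{equation}\label{sievebound}
\sum_{\substack{q\le2Q\\(q,M)=1}}\ \sumstar_{a\bmod qM^2}\ \sum_{\substack{r\bmod M\\ a^nr^{n-1}\equiv c\,(M)}}\Big|S\Big(\frac a{qM^2},r\Big)\Big|^2\ll\|V\|^2\,NM^{n^2-\frac n2+\frac12+\eps}.
\end{equation}
\end{thm}

For long sums the large sieve gives $N^{2+\eps}$ here. We do better by viewing $S(\alpha,r)$ as a Fourier coefficient of a cusp form in $\pi$ and using the invariance of that form under all of $\GL_n(\Q)$. At the primes dividing $M$ we use vectors of the kind introduced by Howe and Rodier \cite{Rod}. These are $p$-adic analogues of the microlocalized vectors of Nelson and Venkatesh \cite{NV}, which have been applied to subconvexity by Nelson \cite{Ne}, Marshall \cite{Ma}, and Hu and Nelson \cite{HN}. Here they reduce \eqref{sievebound} to counting small solutions of a system of congruences.

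\subsection{Applications}

\subsubsection{Second moment} The large sieve bounds the second moment of the central values over $\cF$ by $C^{n/2+\eps}$. Theorem \ref{sieve} saves a power.

\begin{cor}\label{cor1}
For $n\ge13$ we have
$$\sum_{\chi\in\cF}|L(1/2,\pi\otimes\chi)|^2\ll C^{\frac n2-\frac18+\frac1n+\eps}.$$
\end{cor}

\subsubsection{Determination by twisted values} As in the work of Luo and Ramakrishnan \cite{LR}, a twisted first moment recovers the representation.

\begin{cor}\label{cor2}
Let $\pi,\pi'$ be unitary cuspidal on $\GL_n(\A_\Q)$, with $n\ge13$, and let $\Re s>1-\theta_n$. Suppose that $L(s,\pi\otimes\chi)=c_0L(s,\pi'\otimes\chi)$ for a constant $c_0$ and all even primitive $\chi$ of conductor prime to a given positive integer. Then $\pi\cong\pi'$.
\end{cor}

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$ and $e_k(x)=e(x/k)$. A star restricts a sum to reduced residues. Implied constants may depend on $\pi,s,\ell,\omega$ and on $\eps>0$, whose value may change from line to line. The norm $\|V\|$ is the $C^A$-norm for some $A=A(\pi,\eps)$. We always take $T>2n\ell\ff$. The standard row vectors are $e_1,\dots,e_n$, and $e_i^t$ are the corresponding columns.

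\section{Sketch of the proof}

This section is only a guide, and we ignore factors $M^\eps$ in it. Write $\theta=1-\Re s$, take $\ell=1$, and cut the Dirichlet series at $Y$. On average over $\chi$, the terms $1<m\le Y$ contribute about $Y^\theta/C$. By Cauchy's inequality the remainder contributes $Y^{\theta-1/2}(\mathcal M/|\cF|)^{1/2}$, where $\mathcal M$ is a second moment on the critical line. For the family of all characters of conductor about $C$ one has $|\cF|=C^2$ and $\mathcal M\le C^{n/2}$. The choice $Y=C^{n/2}$ then gives Luo's condition $\theta<2/n$. Our family is smaller by a factor $M^2$, so we must save more than $M^2$ over the large sieve.

In Section \ref{S5} we choose $\varphi\in\pi$ with $S(\alpha,r)$ as a Fourier coefficient. In Section \ref{S6} we use Bessel's inequality to bound the left side of \eqref{sievebound} by an integral of $|\varphi|^2$ modulo the rational points of the mirabolic subgroup. Write $N=M^{n(n-1)}B^n$. The domain of this integral lies in about $B^n$ copies of $\GL_n(\Q)\backslash\GL_n(\A)$, indexed by the vectors $v\in\Z^n$ of length about $B$. If we kept all the copies, we would recover the large sieve.

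However, over any given point few copies are needed. The denominator of $\alpha$ produces a second integer vector $w$, of length about $M^{3/2}/B$. Modulo $M$, both vectors can be viewed as elements of the ring $(\Z/M\Z)[E]/(E^n)$, and their product is then a polynomial of degree one. The congruence on $a$ and $r$, which the root numbers supply, imposes one more equation. So $(v,w)$ lies on a variety of dimension $n+1$ modulo $M$.

In Section \ref{S7} we show by Poisson summation that there are $O(M^{(n+1)/2})$ such pairs. For $N=C^{n/2}$ we have $B\approx M^{3/4}$, so we save about $M^{n/4-1}$. This exceeds $M^2$ for $n\ge13$.

\section{Proof of the corollaries}

\subsection{Proof of Corollary \ref{cor1}}
We apply the approximate functional equation \cite[Theorem 5.3]{IK}, a dyadic partition and Mellin inversion. As $\cF$ is closed under conjugation, it remains to bound
\begin{equation}\label{dy}
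\frac1N\sum_{\chi\in\cF}\Big|\sum_m\lambda(m)\bar\chi(m)V(m/N)\Big|^2
\end{equation}
for $N\le C^{n/2+\eps}\le M^{n^2-2}$, together with the same expression for the contragredient $\tilde\pi$. By Lemma \ref{gauss} below, if $\chi$ has conductor $k$, the inner sum equals
$$\tau(\chi)^{-1}\sumstar_{a\bmod k}\chi(a)S(a/k,-\nu(\chi)\bar a).$$
We group the characters by $k$ and $\nu(\chi)$ and use orthogonality. This bounds \eqref{dy} by $N^{-1}$ times the sum over $c$ of the left side of \eqref{sievebound}. Hence \eqref{dy} is $\ll\|V\|^2M^{n^2-n/2+3/2+\eps}$. The corollary follows, since $C^{n/2}\ge M^{n^2-n/4-1/2}$ and $M\ge C^{1/(2n)}$. \qed

\subsection{Proof of Corollary \ref{cor2}}
Letting $T\to\infty$ in Theorem \ref{moment} gives $\lambda_\pi(\ell)=c_0\lambda_{\pi'}(\ell)$ for all $\ell$. Taking $\ell=1$ gives $c_0=1$. Strong multiplicity one now shows that $\pi\cong\pi'$. \qed

\section{Preliminaries}

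\subsection{Twisted $L$-functions}
Let $\chi$ be even and primitive modulo $k$, with $(k,\ff)=1$. Let $\tau(\chi)$ be its Gauss sum and put $\epsilon(\chi)=\tau(\chi)/\sqrt k$. The function $L(s,\pi\otimes\chi)$ is entire, grows polynomially in vertical strips, and satisfies (see \cite{BR,Lu})
\begin{equation}\label{FE}
L(s,\pi\otimes\chi)=\epsilon_k\,\chi(\ff)\epsilon(\chi)^n(\ff k^n)^{\frac12-s}\gamma_\pi(s)L(1-s,\tilde\pi\otimes\bar\chi).
\end{equation}
Here $\epsilon_k$ has modulus one and depends only on $\pi$ and $k$. The factor $\gamma_\pi(s)=L_\infty(1-s,\tilde\pi)/L_\infty(s,\pi)$ is holomorphic for $\Re s\le1/2$, and grows polynomially in vertical strips there.

The next lemma is our substitute for the Ramanujan conjecture.

\begin{lemma}\label{BT}
If $(k,a\ff)=1$ and $k\le x^{2/(n^2+2)}$, then
$$\sum_{m\le x,\ m\equiv a\,(k)}|\lambda(m)|^2\ll x^{1+\eps}/k.$$
\end{lemma}
\begin{proof}
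We have $|\lambda(m)|^2\le\lambda_{\pi\times\tilde\pi}(m)$ for all $m$ by \cite[Lemma 3.1]{JLW}. So the sum is at most a constant times
$$\frac1{\phi(k)}\sum_{\chi\bmod k}\frac{\bar\chi(a)}{2\pi i}\int_{(2)}\sum_m\frac{\lambda_{\pi\times\tilde\pi}(m)\chi(m)}{m^z}\,\Gamma(z)x^z\,dz.$$
Let $\chi$ be induced by the primitive character $\chi^*$ modulo $k^*$. The series is $L(z,\pi\times(\tilde\pi\otimes\chi^*))$ with the Euler factors at $p\mid k$, $p\nmid k^*$ removed. We move the contour to $\Re z=\eps$. Since $(k,\ff)=1$, only the principal character gives a pole, and it contributes $O(x^{1+\eps}/k)$.

On the new line the convexity bound is $(k^*)^{n^2/2+\eps}$ times a power of $|z|$. The Satake parameters at $p\mid k$ satisfy $|\alpha_i/\alpha_j|\le p$ by \cite{JS}, and at most $n^2/2$ of these ratios exceed $1$. So each removed Euler factor costs $O(p^{n^2/2})$. The integral is therefore $\ll x^\eps k^{n^2/2}\le x^{1+\eps}/k$.
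\end{proof}

\subsection{Gauss sums}
Let $\chi$ be primitive modulo $k=qM^2$. The map $b\mapsto\chi(1+qMb)$ is a character of $\Z/M\Z$, which we write as $e_M(\nu(\chi)b)$. By primitivity, $\nu(\chi)$ is a unit modulo $M$.

\begin{lemma}\label{gauss}
For every integer $m$,
$$\tau(\chi)\bar\chi(m)=\sumstar_{\substack{a\bmod k\\ am\equiv-\nu(\chi)\,(M)}}\chi(a)e_k(am).$$
If $\chi'$ is a character modulo $M$, then $\nu(\chi\chi')=\nu(\chi)$ and $\tau(\chi\chi')=\chi'(-\nu(\chi))\tau(\chi)$.
\end{lemma}
\begin{proof}
Without the congruence condition, the identity is standard. Replacing $a$ by $a(1+qMb)$ multiplies the summand by $e_M((\nu(\chi)+am)b)$, so averaging over $b$ inserts the condition. The equality $\nu(\chi\chi')=\nu(\chi)$ holds by definition, and the last claim follows from the case $m=1$.
\end{proof}

\subsection{Whittaker functions}
Let $G=\GL_n$, with centre $Z$. Let $P$ be the subgroup of matrices with last row $e_n$, let $U=U_n$ be the upper unitriangular group, and let $U'=\{u\in U:u_{12}=0\}$. Put $d(y)=\diag(y,1,\dots,1)$, and let $u(x)$ be the elementary matrix with entry $x$ in position $(1,2)$. We write $K_v$ for the standard maximal compact subgroups, and $K(p^j)\subset K_p$ for the principal congruence subgroups. At finite places, Haar measures give volume one to the integral points.

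Let $\psi$ be the standard character of $\Q\backslash\A$, with $\psi_\infty=e$, and put $\psi(u)=\psi(\sum u_{i,i+1})$. For a left $P(\Q)$-invariant function $F$ on $G(\A)$ put
$$F_\psi(g)=\int_{U'(\Q)\backslash U'(\A)}F(ug)\bar\psi(u)\,du .$$
Let $\varphi\in\pi$ be smooth, with Whittaker function $W=\prod_vW_v$. Expanding $x\mapsto\varphi_\psi(u(x)g)$ in a Fourier series and using cuspidality, we get
\begin{equation}\label{fourier}
\varphi_\psi(g)=\sum_{y\in\Q^\times}W(d(y)g).
\end{equation}
We need three further facts.

\smallskip
(W1) The normalized newvector satisfies $W_p(d(y))=\lambda(p^j)p^{-j(n-1)/2}$ if $y\in p^j\Z_p^\times$ with $j\ge0$, and $W_p(d(y))=0$ if $y\notin\Z_p$ \cite{JPSS,Mat}.

(W2) For an irreducible generic unitary representation of $G(\Q_p)$, the integral
$$\|W_p\|^2=\int_{U_{n-1}(\Q_p)\backslash\GL_{n-1}(\Q_p)}|W_p(\diag(h,1))|^2dh$$
defines a $G(\Q_p)$-invariant norm \cite{Be}.

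(W3) For $\sigma>1$, we have the Rankin--Selberg identity \cite{JS}
$$\int_{Z(\A)G(\Q)\backslash G(\A)}|\varphi(g)|^2\sum_{x\in\mathbb P^{n-1}(\Q)}\Big(\frac{|\det g|}{\|xg\|^n}\Big)^\sigma dg=c_n\prod_vI_v(W_v),$$
where $\|\cdot\|$ is the adelic height, $c_n>0$ depends only on the measures, and
$$I_v(W_v)=\int_{K_v}\int_{U_{n-1}(\Q_v)\backslash\GL_{n-1}(\Q_v)}|W_v(\diag(h,1)\kappa)|^2|\det h|^{\sigma-1}dh\,d\kappa .$$
Each $I_v$ is finite, and $I_\infty$ is continuous on smooth vectors \cite{Ja}. For a normalized spherical vector, $I_p=L(\sigma,\pi_p\times\tilde\pi_p)/\zeta_p(n\sigma)\ge1$. This last formula also holds at $\sigma=1$.

\section{Setting up the cusp form}\label{S5}

We begin the proof of Theorem \ref{sieve}. Let $\mathcal P$ be the set of pairs $(\alpha,r)$, with $\alpha=a/(qM^2)$, that occur in \eqref{sievebound}. Distinct $\alpha$ are at least $(4Q^2M^2)^{-1}$ apart modulo $1$. The large sieve inequality \cite[Theorem 7.7]{IK} and Lemma \ref{BT} with $k=1$ therefore bound the left side of \eqref{sievebound} by $\|V\|^2(N+Q^2M^2)N^{1+\eps}$. This suffices for $N\le M^{n^2-n/2}$. From now on we assume
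\begin{equation}\label{range}
M^{n^2-n/2}\le N\le M^{n^2-2},
\end{equation}
and we put
\begin{equation}\label{BB}
B=N^{1/n}M^{1-n},\qquad B'=QM^{4-2n}/B.
\end{equation}

\subsection{The primes dividing $M$}
Let $E$ be the matrix with ones just below the diagonal and zeros elsewhere, so that $e_iE=e_{i-1}$ and $Ee_1^t=e_2^t$. Put
$$t=\diag(M^{-2(n-1)},\dots,M^{-2},1).$$
For $p\mid M$ let $J_p=\Z_p[E]^\times K(p)$. The formula
$$\psi_E(1+X)=\psi_p(M^{-2}\tr(EX))$$
defines a character of $K(p)/K(p^2)$, which is fixed under conjugation by $J_p$.

\begin{lemma}\label{local}
For $p\mid M$, the Whittaker model of $\pi_p$ contains a vector $W_p$ such that
\begin{enumerate}
\item $W_p$ is an eigenvector of $J_p$ and is fixed by $K(p^2)$;
\item $W_p(d(y)t)$ is the indicator function of $y\in1+p\Z_p$;
\item $\vol\big(U(\Q_p)\backslash U(\Q_p)tJ_p\big)\asymp p^{-n(n-1)}\|W_p\|^2$.
\end{enumerate}
\end{lemma}
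\begin{proof}
Since $\pi_p$ is generic and unramified, it is a full unramified principal series. As a representation of $K_p$, it is thus induced from the trivial character of the upper triangular subgroup. By Mackey theory, its $\psi_E$-eigenspace has a basis indexed by the complete flags over $\F_p$ that are stable under $E$. There is exactly one such flag. A vector $W_p$ spanning this eigenspace therefore satisfies (1).

Next we find the support of $W_p$ on $P(\Q_p)$. Suppose that $W_p(y\kappa)\ne0$, where $y=\diag(y_1,\dots,y_n)$, $y_n=1$ and $\kappa\in P(\Z_p)$. Put $E'=\kappa E\kappa^{-1}$. For $X\equiv0\pmod p$ strictly upper triangular, we compute $W_p(y(1+X)\kappa)$ by left and by right equivariance, and get
$$\psi_p\Big(\sum_i\frac{y_i}{y_{i+1}}X_{i,i+1}\Big)=\psi_p(M^{-2}\tr(E'X)).$$
Hence, modulo $p$, the matrix $E'$ vanishes below the subdiagonal and $E'_{i+1,i}\equiv M^2y_i/y_{i+1}$. It follows that $e_{n-i}\kappa^{-1}=e_n(E')^i$ lies in the span of $e_{n-i},\dots,e_n$ modulo $p$. So $\kappa$ is upper triangular modulo $p$. After changing $y$ and multiplying on the left by an element of $U(\Q_p)$, we may assume $\kappa\in K(p)$. Then $E'\equiv E$, and so $y\in tK(p)$.

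Thus the restriction of $W_p$ to $P(\Q_p)$ is supported on $U(\Q_p)t(K(p)\cap P)$. By (W2) it is not zero. We normalize it by $W_p(t)=1$, and (2) follows.

For a compact open subgroup $H$ of $\GL_m(\Q_p)$, with $m=n$ or $n-1$, we have
$$\vol(U_m\backslash U_mtH)=\delta_m(t)^{-1}\frac{\vol(H)}{\vol(U_m\cap H)},\qquad\delta_m(t)=\prod_{i<j\le m}|t_i/t_j|_p .$$
For $m=n$ and $H=J_p$, the fraction is $\asymp p^{-n(n-1)/2}$. For $m=n-1$ and $H$ the principal congruence subgroup of level $p$, the fraction is again $\asymp p^{-n(n-1)/2}$, and the left side is $\|W_p\|^2$. Since $\delta_n(t)=p^{n(n-1)}\delta_{n-1}(t)$, this proves (3).
\end{proof}

\subsection{The other places}
For $p\nmid M$, let $W_p$ be the normalized newvector and $J_p$ its stabilizer in $K_p$. Put $J=\prod_pJ_p$.

At infinity, multiplying the function $y\mapsto W(d(y))$ by $V\in C_c^\infty(\R^\times)$ amounts to replacing $W$ by $\int\hat V(\xi)\pi_\infty(u(\xi))W\,d\xi$. The space of these functions is non-zero and stable under dilation, so it contains $C_c^\infty(\R^\times)$. Fix $W^0$ with $W^0(d(y))=y^{(n-1)/2}$ on $[1,2]$, and put
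$$W_\infty=\int_\R\hat V(\xi)\pi_\infty(u(\xi))W^0\,d\xi,\qquad\text{so that}\qquad W_\infty(d(y))=|y|^{\frac{n-1}2}V(y).$$
By moderate growth, any fixed continuous seminorm of $W_\infty$ is $O(\|V\|)$.

Let $\varphi\in\pi$ have Whittaker function $\prod_vW_v$, and put
$$\Pi=\prod_{p\mid M}\|W_p\|^2 .$$
For $(r,M)=1$, let $g_r\in G(\A)$ have component $B\,d(1/N)$ at infinity, $d(1/r)t$ at each $p\mid M$, and $1$ elsewhere. From \eqref{fourier}, (W1) and Lemma \ref{local}(2) we obtain
\begin{equation}\label{coef}
|\varphi_\psi(u(\alpha_\infty)g_r)|=N^{-\frac{n-1}2}|S(\alpha,r)|,
\end{equation}
where $\alpha_\infty$ is the adele equal to $\alpha$ at infinity and $0$ elsewhere.

\subsection{The mass in the cusp}
Every class in $G(\Q)\backslash G(\A)$ has a representative $g=g_\infty\kappa$ with $\kappa\in G(\hat\Z)$. Let $\mu_1\le\dots\le\mu_n$ be the successive minima of the lattice $\Z^ng_\infty$, rescaled to covolume one. Put
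$$\hgt(g)=\mu_1^{-n}+\mu_n^n .$$

\begin{lemma}\label{cusp}
For each fixed $D$ in the enveloping algebra of $G(\R)$,
$$\int_{Z(\A)G(\Q)\backslash G(\A)}|D\varphi(g)|^2\hgt(g)\,dg\ll\|V\|^2M^\eps\,\Pi .$$
\end{lemma}
\begin{proof}
Apply (W3) with $\sigma=1+\eps$. The sum over $x$ is at least $\mu_1^{-n\sigma}\gg\mu_1^{-n}$. The places not dividing $M$ contribute $O(\|V\|^2)$ to the product. For $p\mid M$, every $K_p$-translate of $W_p$ is fixed by $K(p^2)$, and so it vanishes at $\diag(h,1)$ unless $|\det h|_p\le p^{n(n-1)}$. By (W2), $I_p\le p^{n(n-1)\eps}\|W_p\|^2$. This deals with the term $\mu_1^{-n}$.

The first minimum of the dual lattice is $\asymp\mu_n^{-1}$. So for the term $\mu_n^n$ we repeat the argument with $g\mapsto D\varphi({}^tg^{-1})$, which lies in $\tilde\pi$. At $p$, its Whittaker function with respect to $\bar\psi$ is $\tilde W_p(g)=W_p(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element. We have $\|\tilde W_p\|=\|W_p\|$ for $p\mid M$, because both sides are invariant Hermitian norms on $\pi_p$ and they agree on the spherical vector.
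\end{proof}

\section{Application of Bessel's inequality}\label{S6}

Let $R=d(\GL_1)U$.

\begin{lemma}\label{bessel}
If $F$ is a bounded Borel function on $P(\Q)\backslash G(\A)$, then
$$\int_{R(\Q)\backslash G(\A)}|F_\psi|^2\le\int_{P(\Q)\backslash G(\A)}|F|^2 .$$
\end{lemma}
\begin{proof}
For $2\le m\le n$, let $U^{(m)}$ be the unipotent radical of the standard parabolic subgroup of type $(m,1,\dots,1)$, and let $F_m$ be the $\psi$-coefficient of $F$ along it. Let $P_m\subset\GL_m$ be the mirabolic subgroup, and put $R_m=P_mU^{(m)}$. Then $(R_n,F_n)=(P,F)$ and $(R_2,F_2)=(R,F_\psi)$.

Let $m\ge3$. The unipotent radical of $P_m$ is a vector group of dimension $m-1$, and $\GL_{m-1}(\Q)$ permutes the non-trivial characters of $(\Q\backslash\A)^{m-1}$ transitively. Bessel's inequality on this compact group reads
$$\sum_{\gamma\in R_{m-1}(\Q)\backslash R_m(\Q)}|F_{m-1}(\gamma g)|^2\le\int_{(\Q\backslash\A)^{m-1}}|F_m(ug)|^2du .$$
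We integrate this over $R_m(\Q)\backslash G(\A)$ and unfold, for $m=3,\dots,n$ in turn.
\end{proof}

Fix a compact neighbourhood $\Omega$ of the identity in the group of real lower triangular matrices with positive diagonal. Put
$$\fM=\bigcup_{(\alpha,r)\in\mathcal P}U'(\A)\,\big\{u(x):|x_\infty-\alpha|\le1/N,\ x_{\rm fin}\in\hat\Z\big\}\,g_r\,\Omega J$$
and
$$\cN(g)=\#\{e_n\gamma:\gamma\in G(\Q),\ \gamma g\in\fM\}.$$

\begin{lemma}\label{reduction}
There is a fixed finite set of operators $D$ such that
$$\sum_{(\alpha,r)\in\mathcal P}|S(\alpha,r)|^2\ll\frac{NM^{n(n-1)}}\Pi\sum_D\int_{G(\Q)\backslash G(\A)}|D\varphi(g)|^2\cN(g)\,dg .$$
\end{lemma}
\begin{proof}
Let $F$ be $D\varphi$ times the indicator function of $P(\Q)\fM$. As $\fM$ is left $U'(\A)$-invariant, we have $F_\psi=(D\varphi)_\psi$ on $\fM$. The map $\gamma\mapsto e_n\gamma$ identifies $P(\Q)\backslash G(\Q)$ with $\Q^n\setminus\{0\}$. So Lemma \ref{bessel} gives
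\begin{equation}\label{B1}
\int_{d(\Q^\times)U(\A)\backslash G(\A)}\int_{\Q\backslash\A}|F_\psi(u(x)g)|^2dx\,dg\le\int_{G(\Q)\backslash G(\A)}|D\varphi|^2\cN .
\end{equation}

The sets $U(\A)\backslash U(\A)g_r\Omega J$, for $r$ running over the reduced classes modulo $M$, embed disjointly in the outer domain on the left. Indeed, suppose that $d(y)g_r\Omega J$ meets $U(\A)g_{r'}\Omega J$, with $y\in\Q^\times$. Determinants show that $y$ is positive and a unit at every prime, so $y=1$. For $p\mid M$, an upper triangular element of $J_p$ is scalar modulo $p$, and hence $r\equiv r'\pmod M$.

On each of these sets we write $g=g_rh\kappa$ with $h\in\Omega$ and $\kappa\in J$. The archimedean measure is $N^{n-1}dh$, for a fixed smooth positive measure $dh$. By Lemma \ref{local}(3), the finite part has volume $\asymp M^{-n(n-1)}\Pi$.

In the inner integral we keep only those $x$ with $x_\infty=\alpha+\xi/N$, $|\xi|\le1$ and $x_{\rm fin}\in\hat\Z$, where $(\alpha,r)\in\mathcal P$. These arcs are disjoint by \eqref{range}. The integrand does not depend on $\kappa$, because $\varphi$ is an eigenvector of $J$. It does not depend on $x_{\rm fin}$, because only integers $y$ contribute to \eqref{fourier}. Hence the left side of \eqref{B1} is
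$$\gg N^{n-2}M^{-n(n-1)}\Pi\sum_{(\alpha,r)\in\mathcal P}\int_\Omega\int_{-1}^1\big|(D\varphi)_\psi(u(\alpha_\infty)g_ru(\xi)h)\big|^2d\xi\,dh .$$
Now sum over all monomials $D$ up to a suitable fixed degree. By Sobolev's inequality in $(\xi,h)$, the sum of the double integrals is $\gg|\varphi_\psi(u(\alpha_\infty)g_r)|^2$. The lemma follows from \eqref{coef}.
\end{proof}

\section{The counting problem}\label{S7}

By \eqref{BB}, $|\det g|\asymp1$ on $\fM$, and hence on the support of $\cN$. In this section we show that
\begin{equation}\label{count}
\cN(g)\ll M^{\frac{n+1}2}\hgt(g).
\end{equation}
We take $g=g_\infty\kappa$ with $\kappa\in G(\hat\Z)$ and $|\det g_\infty|\asymp1$, and with the rows of $g_\infty$ forming a Minkowski reduced basis.

Let $\cA=(\Z/M\Z)[E]$. For $f=\sum_{i<n}f_iE^i\in\cA$, we write
$$\langle f\rangle=e_nfe_1^t=f_{n-1}.$$

\subsection{A second integer vector}

\begin{lemma}\label{pair}
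There is a set of $O(1)$ units $b$ modulo $M$, depending only on $\kappa$ and $c$, with the following property. Every $v$ counted by $\cN(g)$ lies in $\Z^n$, and there is a column vector $w\in\Z^n$ such that
\begin{equation}\label{size}
|vg_\infty|\ll B,\qquad|g_\infty^{-1}w|\ll B',
\end{equation}
and such that, for one of these $b$ and some $j\in\cA^\times$, $z\in\Z/M\Z$,
\begin{equation}\label{cong}
v\kappa\equiv e_nj,\qquad\kappa^{-1}w\equiv j^{-1}(bj_0+zE)e_1^t\pmod M.
\end{equation}
\end{lemma}
\begin{proof}
Let $v=e_n\gamma$, where $\gamma g=u'u(x)g_rh\kappa'$ as in the definition of $\fM$, and $\alpha=a/(qM^2)$. Let $j\in\cA^\times$ be the reduction of $\kappa'\in J$ modulo $M$. Comparing last rows gives $vg_\infty=Be_nh$ and $v\kappa=e_n\kappa'$. This proves the claims about $v$.

Define the rational vector
$$w=qM^{4-2n}\gamma^{-1}(e_2^t+\alpha e_1^t).$$
Since $U'$ fixes $e_1^t$ and $e_2^t$, we have
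$$g^{-1}w=qM^{4-2n}(g_rh\kappa')^{-1}\big(e_2^t+(\alpha-x)e_1^t\big).$$
At infinity $N|\alpha-x_\infty|\le1$, so the right side is $O(B')$. At $p\nmid M$ it is integral, because $q\alpha\in\Z_p$. At $p\mid M$ it equals
$$(\kappa_p')^{-1}\big(qe_2^t+(a-qM^2x_p)re_1^t\big).$$
Thus $w\in\Z^n$ and $\kappa^{-1}w\equiv j^{-1}(ar+qE)e_1^t\pmod M$. This is \eqref{cong} with $b=ar/j_0$ and $z=q$.

It remains to restrict $b$. Comparing the valuations of the determinants at all primes gives $\det\gamma=\pm M^{-n(n-1)}$. Comparing the determinants themselves at $p\mid M$ then gives $j_0^n\equiv\pm r\det\kappa\pmod M$. Hence
$$b^n\equiv\pm a^nr^{n-1}/\det\kappa\equiv\pm c/\det\kappa\pmod M,$$
which has at most $2n^\omega$ solutions.
\end{proof}

\subsection{Analysis of the character sum}
Define $\eta,\eta'$ by $M/B=M^\eta$ and $M/B'=M^{\eta'}$. By \eqref{param}, \eqref{range} and \eqref{BB}, we have $2/n\le\eta\le1/2$ and $\eta+\eta'=\frac12+\frac1{n+1}$. Therefore
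\begin{equation}\label{eta}
0\le\eta,\eta'\le1,\qquad\eta+\eta'\ge\frac12,\qquad n\eta+(n-1)\eta'\ge\frac{n+1}2 .
\end{equation}
Let $p\mid M$. For $f\in\F_p[E]$, let $\ord f$ be the largest $i\le n$ with $f\in E^i\F_p[E]$. For $b\in\F_p^\times$ and $f,f'\in\F_p[E]$ put
$$\fC_p(f,f')=\sum_{j\in\F_p[E]^\times}\ \sum_{z\in\F_p}e_p\big(\langle fj+f'j^{-1}(bj_0+zE)\rangle\big).$$

\begin{lemma}\label{charsum}
We have $|\fC_p(f,f')|\le n\,p^{\frac{n+1}2+\eta\ord f+\eta'\ord f'}$.
\end{lemma}
\begin{proof}
Let $m=\min(\ord f,\ord f')$. If $f=0$ and $m\ge n-1$, the trivial bound $p^{n+1}$ suffices, by the last inequality in \eqref{eta}. In all other cases we prove that
\begin{equation}\label{sqrt}
|\fC_p(f,f')|\le n\,p^{(n+1+m)/2},
\end{equation}
which suffices because $\eta+\eta'\ge1/2$.

If $m=n-1$ and $f\neq0$, the phase is $f_{n-1}j_0+bf'_{n-1}$. Then $|\fC_p|=p^n$, and \eqref{sqrt} holds.

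Now let $l=n-m\ge2$. We follow the classical evaluation of Kloosterman sums to prime power moduli. Divide $f$ and $f'$ by $E^m$, keeping the same names, so that $(f_0,f_0')\ne(0,0)$. The sum becomes $p^m$ times the corresponding sum over $\mathcal R=\F_p[E]/(E^l)$, where $\langle\cdot\rangle$ is now the coefficient of $E^{l-1}$. Write $j=j_0y$ with $y\in1+E\mathcal R$, and replace $z$ by $bj_0z$. The phase becomes
$$\langle j_0fy+bf'(1+zE)y^{-1}\rangle .$$
Multiplying $y$ by $1+xE^{l-1}$, with $x\in\F_p$, adds $x(j_0f_0-bf_0')$ to it. So the sum over $y$ vanishes unless $j_0f_0=bf_0'$. This holds for at most one $j_0$, and the common value $\beta$ is then non-zero.

Every element of $1+E\mathcal R$ has a unique square root in that group. After a multiplicative shift of $y$, the phase is $\beta\langle\rho(y+y^{-1})\rangle$, where
$$\rho=\Big(\frac{ff'}{f_0f_0'}\Big)^{1/2}(1+zE)^{1/2}.$$
The substitution $x=\rho^{1/2}(y^{1/2}-y^{-1/2})$ is a bijection from $1+E\mathcal R$ to $E\mathcal R$, and $\rho(y+y^{-1})=2\rho+x^2$. Thus
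$$\fC_p=p^m\sum_{x\in E\mathcal R}e_p(\beta\langle x^2\rangle)\sum_{z\in\F_p}e_p(2\beta\langle\rho\rangle).$$
The quadratic form $\langle x^2\rangle$ has rank $l-2$ in $l-1$ variables, so the sum over $x$ has modulus $p^{l/2}$. The function $\langle\rho\rangle$ is a polynomial in $z$ of degree $l-1$, since its leading coefficient $\binom{1/2}{l-1}$ is non-zero for $p>2n$. By Weil's bound \cite[Chapter 11]{IK}, the sum over $z$ has modulus at most $(l-2)p^{1/2}$. This proves \eqref{sqrt}.
\end{proof}

\subsection{Poisson summation}

\begin{lemma}\label{cubes}
Fix $b$ and $\kappa$. Let $v$ run over the integer points of any translate of $[0,B]^n$, and $w$ over those of any translate of $[0,B']^n$. The number of pairs $(v,w)$ satisfying \eqref{cong} for some $j,z$ is $O(M^{(n+1)/2})$.
\end{lemma}
\begin{proof}
Majorize the indicator function of $[0,1]^n$ by a non-negative Schwartz function whose Fourier transform is supported in $[-1,1]^n$. For each $j$ and $z$, apply Poisson summation to $v$ and $w$ in their residue classes modulo $M$. With $H=M^\eta$ and $H'=M^{\eta'}$, the number of pairs is
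\begin{equation}\label{poisson}
\ll\frac1{(HH')^n}\sum_{\substack{h,h'\in\Z^n\\|h|_\infty\le H,\ |h'|_\infty\le H'}}\Big|\sum_{j\in\cA^\times}\sum_{z\bmod M}e_M\big(\langle fj+f'j^{-1}(bj_0+zE)\rangle\big)\Big|.
\end{equation}
Here $f,f'\in\cA$ are defined by $\kappa^{-1}h\equiv fe_1^t$ and $h'\kappa\equiv e_nf'$. Write $\ord_pf$ for the order of the reduction of $f$ modulo $p$. By the Chinese remainder theorem and Lemma \ref{charsum}, the inner sum is
$$\ll M^{\frac{n+1}2}\prod_{p\mid M}p^{\eta\ord_pf+\eta'\ord_pf'}.$$

Fix integers $0\le m_p\le n$ for $p\mid M$. The vectors $h$ with $\ord_pf\ge m_p$ for all $p$ form a lattice of index $\Delta=\prod p^{m_p}$ containing $M\Z^n$. It has a triangular basis whose diagonal entries $d_i$ divide $M$ and have product $\Delta$. The number of its points with $|h|_\infty\le H$ is therefore at most
$$\prod_i(1+2H/d_i)\le\prod_i3Hd_i^{-\eta}=(3H)^n\Delta^{-\eta}.$$
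There are $O(1)$ choices of $(m_p)$, so $\sum_h\prod_pp^{\eta\ord_pf}\ll H^n$. The same argument applies to $h'$. Hence \eqref{poisson} is $O(M^{(n+1)/2})$.
\end{proof}

We can now prove \eqref{count}. Since the rows of $g_\infty$ are reduced, \eqref{size} gives $v_i\ll B/\mu_i$ and $w_i\ll B'\mu_i$. This region is covered by $O(\prod_i\max(\mu_i,\mu_i^{-1}))$ pairs of cubes as in Lemma \ref{cubes}. As $\prod\mu_i\asymp1$, we have
$$\prod_i\max(\mu_i,\mu_i^{-1})\asymp\prod_{\mu_i<1}\mu_i^{-2}\asymp\prod_{\mu_i>1}\mu_i^2 .$$
One of the last two products has at most $n/2$ factors, so all three are $O(\hgt(g))$. Lemmas \ref{pair} and \ref{cubes} now give \eqref{count}.

\section{Proof of Theorem \ref{sieve}}

We insert \eqref{count} in Lemma \ref{reduction}. Since $\cN$ is supported on $|\det g|\asymp1$, we may pass to the quotient by $Z(\A)$ at the cost of a constant. By Lemma \ref{cusp},
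$$\sum_{(\alpha,r)\in\mathcal P}|S(\alpha,r)|^2\ll\|V\|^2NM^{n(n-1)+\frac{n+1}2+\eps},$$
which is \eqref{sievebound}. \qed

\section{Proof of Theorems \ref{main} and \ref{moment}}

Choose $\theta$ with $2/n\le\theta<\theta_n$ and $\Re s\ge1-\theta$. Note that $\theta<1/2$. Put $\delta=\theta_n-\theta$, assume that $\omega\ge1/\delta$, and let
$$Y=M^{n^2-\frac n2+\frac52}.$$
From \eqref{theta} and \eqref{param} we find that
\begin{equation}\label{exponents}
\frac{Y^{\theta}}C=Y^{-\delta}M^{-\frac1{2(n+1)}},\qquad MY^{-\frac1{n^2+2}}=M^{\frac{n-1}{2(n^2+2)}}\le M^{\frac1{2(n+1)}}.
\end{equation}
Let $V_1(x)=\frac1{2\pi i}\int_{(2)}x^{-u}e^{u^2}\frac{du}u$. Then $V_1(x)=1+O(x)$, and $V_1(x)\ll_A(1+x)^{-A}$ for every $A$. Shifting the contour gives $L(s,\pi\otimes\chi)=L_1(\chi)-L_2(\chi)$, where
\begin{align*}
L_1(\chi)&=\sum_m\frac{\lambda(m)\chi(m)}{m^s}V_1\Big(\frac mY\Big),\\
L_2(\chi)&=\frac1{2\pi i}\int_{(-1)}L(z,\pi\otimes\chi)Y^{z-s}e^{(z-s)^2}\frac{dz}{z-s}.
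\end{align*}

\subsection{The first sum}
In the average of $\bar\chi(\ell)L_1(\chi)$, the term $m=\ell$ gives $\lambda(\ell)\ell^{-s}+O(1/Y)$. The terms $m>YM^\eps$ are negligible. For any other $m$, only $O(1)$ primes $q\ge Q$ divide $m^2-\ell^2$. Orthogonality of characters then gives
$$\sum_{\chi\in\cF}\chi(m)\bar\chi(\ell)\ll Q\sum_{k\mid(M^2,\,m^2-\ell^2)}k .$$

Fix $k\mid M^2$ and $1\le x\le YM^\eps$. The condition $k\mid m^2-\ell^2$ confines $m$ to $O(1)$ reduced classes modulo $k$. Let $k'$ be the largest divisor of $k$ not exceeding $x^{2/(n^2+2)}$. Then either $k'=k$ or $k'\ge x^{2/(n^2+2)}/(2T)$. As $x\le M^{n^2+2}$, in both cases $k/k'\ll TM^2x^{-2/(n^2+2)}$. By Cauchy's inequality and Lemma \ref{BT} for the modulus $k'$,
\begin{align*}
k\sum_{\substack{m\le x\\k\mid m^2-\ell^2}}|\lambda(m)|&\ll M^\eps k\Big(\frac xk+1\Big)^{1/2}\Big(\frac x{k'}\Big)^{1/2}\\
&\ll M^\eps\big(T^{1/2}Mx^{1-\frac1{n^2+2}}+M^2x^{1/2}\big).
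\end{align*}
We multiply by $x^{\theta-1}$ and sum over dyadic $x$. Using $|\cF|\gg QCM^{-\eps}$, \eqref{exponents} and $T\le M^\delta$, we see that the terms $m\ne\ell$ contribute
\begin{equation}\label{first}
\ll\frac{M^\eps}C\big(T^{1/2}MY^{\theta-\frac1{n^2+2}}+M^2\big)\ll M^{\delta/2+\eps}Y^{-\delta}+\frac{M^\eps}Q\ll M^{-\delta}.
\end{equation}

\subsection{The dual sum}
In $L_2(\chi)$ we apply \eqref{FE} and expand the Dirichlet series. We then split it by a smooth partition of unity $V_0(m/N)$, where $V_0$ is supported in $[1,2]$ and $N\geq1/2$ runs over powers of $\sqrt2$. Since $C^n/Y\le M^{n^2-3}$, the pieces with $N>M^{n^2-2}$ are negligible, as we see by moving the contour far to the left.

In the other pieces we move the contour to $z=\frac12+i\xi$, crossing no poles. Put $V(x)=V_0(x)x^{-1/2+i\xi}$. Up to a negligible error,
\begin{equation}\label{dual}
\sum_{\chi\in\cF}\bar\chi(\ell)L_2(\chi)\ll Y^{\theta-\frac12}\sum_{N\le M^{n^2-2}}N^{-1/2}\int_\R e^{-\xi^2/2}\sum_q|\mathcal D_q|\,d\xi,
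\end{equation}
where
$$\mathcal D_q=\sum_{\chi\in\cF_q}\chi(\ff\bar\ell)\epsilon(\chi)^n\sum_m\lambda_{\tilde\pi}(m)\bar\chi(m)V(m/N)$$
and $\cF_q$ is the set of $\chi\in\cF$ of conductor $k=qM^2$. Let $\tilde S$ denote the sum $S$ formed with $\tilde\pi$. By Lemma \ref{gauss},
$$\mathcal D_q=\sumstar_{a\bmod k}\ \sumstar_{r\bmod M}b_q(a,r)\tilde S(a/k,r),$$
where
$$b_q(a,r)=\frac1{\sqrt k}\sum_{\substack{\chi\in\cF_q\\\nu(\chi)\equiv-ar\,(M)}}\chi(a\ff\bar\ell)\epsilon(\chi)^{n-1}.$$

We need two properties of $b_q$. First, fixing the class of $ar$ modulo $M$ and using orthogonality in $a$, we get
$$\sum_{a,r}|b_q(a,r)|^2\le|\cF_q|.$$
Second, let $p\mid M$ and let $\chi'$ be an even character modulo $p$. Multiplication by $\chi'$ permutes the characters in the sum def\/ining $b_q(a,r)$. By Lemma \ref{gauss}, it multiplies each term by $\chi'(a^nr^{n-1}\ff\bar\ell)$. So $b_q(a,r)=0$ unless
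$$a^nr^{n-1}\ff\equiv\pm\ell\pmod p\qquad\text{for every }p\mid M.$$
This leaves $2^\omega$ classes for $a^nr^{n-1}$ modulo $M$, and they do not depend on $q$.

Cauchy's inequality and Theorem \ref{sieve} for $\tilde\pi$ now give
$$\sum_q|\mathcal D_q|\ll(1+|\xi|)^AM^\eps\,|\cF|^{1/2}\Big(\frac{NY}{M^2}\Big)^{1/2}.$$
Inserting this in \eqref{dual} and using \eqref{exponents}, we obtain
$$\frac1{|\cF|}\sum_{\chi\in\cF}\bar\chi(\ell)L_2(\chi)\ll\frac{M^\eps Y^\theta}{M|\cF|^{1/2}}\ll\frac{M^\eps Y^\theta}C\ll M^{-\delta}.$$
Together with \eqref{first}, this proves Theorem \ref{moment}.

For $\ell=1$ the average tends to $1$. So for all large $T$, the family $\cF$ contains a character with $L(s,\pi\otimes\chi)\ne0$. Every prime factor of its conductor is at least $T$, and Theorem \ref{main} follows. \qed

\end{document}
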